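\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\hgt}{ht}

\title[The range of Koenigs' theorem]{The range of Koenigs' theorem: Schr\"oder's equation for an arbitrary invertible linear part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
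Let $\varphi$ be a holomorphic germ fixing the origin of $\C^d$, with invertible derivative $A$. A solution of Schr\"oder's equation reduces the composition operator $C_\varphi$ to $C_A$. We determine all matrices $A$ for which formal solvability of this equation always implies holomorphic solvability. The eigenvalues may have any moduli, and resonances and Jordan blocks are allowed. Two conditions are together necessary and sufficient. The first is arithmetic and concerns length functions on the point spectrum of $C_A$. The second is that $A$ is diagonalizable or that one of $A$, $A^{-1}$ is power bounded. Necessity of the first condition comes from an extremal problem for eigenfunctionals.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\mathcal O$ be the algebra of germs of holomorphic functions at the origin of $\C^d$. A holomorphic germ $\varphi$ with $\varphi(0)=0$ and invertible derivative $A=\varphi'(0)$ acts on $\mathcal O$ by $C_\varphi g=g\circ\varphi$. A \emph{linearizer} of $\varphi$ is a formal series $h(z)=z+O(z^2)$ such that
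\[\varphi\circ h=h\circ A.\]
Its inverse $\kappa$ solves \emph{Schr\"oder's equation} $\kappa\circ\varphi=A\kappa$. If $h$ converges, then $C_\varphi$ is similar to $C_A$. If moreover $A$ is diagonal, the monomials in $\kappa$ diagonalize $C_\varphi$. The subject begins with the following result \cite{Ko}.

\begin{thm}[Koenigs]
If $d=1$ and $0<|A|<1$, then $\varphi$ has a unique linearizer, and it converges.
\end{thm}

For self-maps of the disc, Arendt, C\'elari\`es and Chalendar \cite{ACC} constructed the corresponding projections $g\mapsto\langle\Psi_n,g\rangle\kappa^n$ and used them to solve the inhomogeneous Schr\"oder equation. They also used the functionals $\Psi_n$, which are eigenvectors of the adjoint, to locate the spectrum on spaces that do not contain $\kappa^n$. The algebraic side of this construction needs only a formal linearizer. We ask how far its analytic side extends.

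\begin{defn}
A matrix $A\in GL_d(\C)$ is a \emph{Koenigs matrix} if every holomorphic germ with derivative $A$ which has a linearizer has a convergent one.
\end{defn}

Let $\lambda_1,\dots,\lambda_n$ be the distinct eigenvalues of $A$, let $\lambda_0=1$, and write $\N_0=\{0,1,2,\dots\}$. The point spectrum of $C_A$ is the multiplicative monoid
\[\Sigma=\{\lambda^\alpha=\lambda_1^{\alpha_1}\cdots\lambda_n^{\alpha_n}:\alpha\in\N_0^n\}.\]
The small divisors are recorded by the sets
\[W_s=\{\mu\in\Sigma:\ 0<|\mu/\lambda_j-1|\le e^{-s}\text{ for some }0\le j\le n\},\qquad s=1,2,\dots\]
A \emph{length function} on $\Sigma$ is a map $H:\Sigma\to[0,\infty)$ with $H(\mu\nu)\le H(\mu)+H(\nu)$.

\begin{defn}
The matrix $A$ satisfies the \emph{length condition} if there are length functions $H_1\ge H_2\ge\cdots$ on $\Sigma$ such that $H_{s+1}\le H_s-1$ on $W_s$ for every $s$.
\end{defn}

Our main result is the complete list of Koenigs matrices.

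\begin{thm}\label{th:main}
A matrix $A\in GL_d(\C)$ is a Koenigs matrix if and only if both of the following hold:
\begin{itemize}
\item[(a)] $A$ satisfies the length condition;
\item[(b)] $A$ is diagonalizable, or $A$ or $A^{-1}$ is power bounded.
\end{itemize}
\end{thm}

A \emph{resonance} is a relation $\lambda^\alpha=\lambda_j$ with $|\alpha|\ge2$ and $j\ge1$. Every germ with derivative $A$ has a linearizer precisely when there is no resonance. So \emph{all} these germs are holomorphically linearizable if and only if $A$ is nonresonant and satisfies (a) and (b).

Let us compare this with earlier work. For diagonalizable $A$, sufficient conditions were found by Siegel \cite{Si} and Brjuno \cite{Br}, and with resonances by R\"ussmann \cite{Ru}; see also \cite{Po,Ra}. Brjuno's condition is the case of (a) in which all $H_s$ are multiples of the word length (Remark~\ref{rem:brjuno}). Yoccoz \cite{Yo} proved that it is necessary for $d=1$; see \cite{DLZ} for recent work on polynomials. The question of necessity for $d\ge2$, resonances included, is raised in \cite[\S3.7]{Ab}; see also Herman's survey \cite{He}. The authors of \cite{FMS} report the expectation that Brjuno's condition is not optimal there, and Argentieri and Corsi \cite{AC} work with a weaker condition on the torus. As for Jordan blocks, Yoccoz \cite{Yo} gave divergent examples, and DeLatte--Gramchev \cite{DG} and Mi--Stolovitch \cite{MS} obtained convergence for certain classes of matrices under Diophantine conditions.

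Our proof of sufficiency combines Siegel's counting of small divisors with a Newton scheme. For necessity we use Il'yashenko's idea of exploiting polynomial dependence on parameters \cite{Il}, in the form given by P\'erez-Marco \cite{PM}. We also borrow from Yoccoz the device of adding a dominant term by the maximum principle. The central step is an extremal problem for the analogues of the functionals $\Psi_n$. It uses no invariant domain, which is why the moduli of the eigenvalues play no role in it.

The plan is as follows. Section~\ref{sec:2} collects facts on linearizers and length functions. Sufficiency is proved in Section~\ref{sec:3} and the necessity of (b) in Section~\ref{sec:4}. The extremal problem is studied in Section~\ref{sec:5}, and the necessity of (a) is deduced in Section~\ref{sec:6}. Section~\ref{sec:7} returns to composition operators and gives an example. Throughout, $C$ denotes a constant which may change from line to line.

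\section{Linearizers and length functions}\label{sec:2}

Let $E_j$ be the generalized eigenspace of $\lambda_j$. Write $A=A_0e^{\cN}$, where $A_0=\lambda_j$ on $E_j$ and $\cN$ is nilpotent and preserves each $E_j$. We use coordinates adapted to $\C^d=\bigoplus E_j$. Each monomial then has a multidegree $\alpha\in\N_0^n$. For vectors and polynomial maps, $|\cdot|$ is the sum of the moduli of the coefficients.

A formal map $g=O(z^2)$ is the sum of its \emph{blocks} $g_{\alpha,j}$, of multidegree $\alpha$ and with values in $E_j$. The \emph{exponent} of this block is $\gamma=\alpha-e_j\in\Z^n$, and the block is \emph{resonant} if $\lambda^\gamma=1$. Exponents add when one block is substituted for a variable in another. The operator
\[\cL g=g\circ A-Ag\]
preserves each space of blocks and has the single eigenvalue $\lambda^\alpha-\lambda_j$ there. The equation for a linearizer of $A+f$ is $\cL h=f\circ h$.

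\begin{lem}\label{lem:formal}
Let $h$ be a linearizer of a formal map $A+f$, $f=O(z^2)$.
\begin{itemize}
\item[(a)] The lowest homogeneous part of $f$ lies in $\rg\cL$.
\item[(b)] The formal vector field $h_*\cN=(h'\,\cN z)\circ h^{-1}$ does not depend on the choice of $h$.
\item[(c)] If $h-\Id$ has no resonant block and some linearizer converges, then $h$ converges.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) follows from $\cL h=f\circ h$. Any other linearizer is $h\circ c$ with $\cL c=0$. So $c-\Id$ has only resonant blocks, and $c$ commutes with $A_0$. Hence $c$ commutes with $e^{t\cN}$ for integer $t$, and then for all $t$, since the dependence on $t$ is polynomial in each degree. This gives (b). In (c), a nonresonant block composed with $c$ consists of nonresonant blocks. Thus $c$ is a subseries of $h\circ c$. If the latter converges, so do $c$ and $h$.
\end{proof}

The next lemma is the principle of \cite{Il,PM}.

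\begin{lem}\label{lem:baire}
Let $p_\iota$ be continuous polynomials on a complex Banach space, of degree at most $N_\iota$, where $N_\iota\ge1$. If $\sup_\iota|p_\iota(f)|^{1/N_\iota}$ is finite for every $f$, then it is bounded on the unit ball.
\end{lem}
\begin{proof}
By Baire's theorem it is bounded on some ball. Restrict to complex lines through its centre. A polynomial of degree $N$ which is bounded by $M$ for $|\zeta|\le\delta$ is bounded by $M(|\zeta|/\delta)^N$ for $|\zeta|\ge\delta$.
\end{proof}

Length functions make sense on any commutative monoid. Call a sequence $(U_s)$ of subsets \emph{sparse} if there are length functions $H_s$ with $H_{s+1}\le H_s-\mathbf 1_{U_s}$. We put $B_i=10^i$.

\begin{lem}\label{lem:sparse}
\begin{itemize}
\item[(a)] Sparseness is preserved by passing to subsets, by finite unions, by shifting the index, by changing finitely many terms, and by inverse images under homomorphisms. A sequence is sparse if its inverse image under a surjective homomorphism is.
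\item[(b)] A decreasing sequence $(U_s)$ is sparse if there are $\eps>0$ and length functions $G_i$ such that, for large $i$, $G_{i+1}\le G_i$ everywhere and $G_{i+1}\le G_i-\eps B_i$ on $U_{11B_i}$.
\end{itemize}
Now let the monoid be $\cM=\Z^a\times\N_0^b$.
\begin{itemize}
\item[(c)] If $(U_s)$ is sparse, $0\notin U_s$ for all $s$, and $\beta\in\cM$, then $(U_s+\beta)$ is sparse.
\item[(d)] Let $\alpha_l$ be one of the nonnegative coordinates. If $1\le\alpha_l\le M$ and $s\le M|\alpha|$ on $U_s$, with $M$ fixed, then $(U_s)$ is sparse.
\end{itemize}
\end{lem}
\begin{proof}
(a) For unions, add the length functions. For initial terms, add constants. For the last assertion, take infima over the fibres. The rest is clear.

(b) Interpolate linearly between $G_i$ at $s=11B_i$ and $G_{i+1}$ at $s=11B_{i+1}$, and multiply by $99/\eps$.

(c) We may assume $H_s(0)=0$, so that $H_s(\alpha)\le M|\alpha|$ for some $M$. Put $H'_s(\alpha)=H_s(\alpha-\beta)+M|\beta|$ if $\alpha-\beta\in\cM$, and $H'_s(\alpha)=M|\alpha|$ otherwise. Then $H'_s\le M|\cdot|$ everywhere. Subadditivity follows by considering whether none, one or both of the summands lie in $\beta+\cM$.

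(d) Take $H_s(\alpha)=\max(2M^2|\alpha|-s\alpha_l,\,0)$.
\end{proof}

Two further pieces of notation will be needed. Let
\[J=\{j\ge1:\lambda_j^{-1}\in\Sigma\},\qquad \hgt(\gamma)=\sum_{j\notin J}\gamma_j\quad(\gamma\in\Z^n).\]
The $\lambda_j$ with $j\in J$ generate the group $\Sigma^\times$ of units of $\Sigma$. For $\alpha\in\N_0^n$ we have $\lambda^\alpha\in\Sigma^\times$ if and only if $\hgt(\alpha)=0$. The \emph{height} of a block is the value of $\hgt$ at its exponent. It is at least $-1$.

\section{Convergence of the diagonalization}\label{sec:3}

In this section $A$ satisfies (a) and (b) of Theorem~\ref{th:main}, and $\varphi=A+f$ is a holomorphic germ which has a linearizer.

\begin{thm}\label{th:suff}
The germ $\varphi$ has a convergent linearizer.
\end{thm}

By Lemma~\ref{lem:sparse}(a) we may choose the decreasing length functions so that, for $0\le j\le n$,
\begin{equation}\label{eq:drop}
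H_{s+1}(\mu)\le H_s(\mu)-1\qquad\text{whenever }0<|\mu/\lambda_j-1|\le2^{n+1}e^{-s}.
\end{equation}
Put $\eps_\gamma=\min(1,|\lambda^\gamma-1|)$ if $\lambda^\gamma\ne1$, and $\eps_\gamma=1$ otherwise. Condition (b) enters only through the following lemma.

\begin{lem}\label{lem:R}
There are $C,m\ge1$ and a linear map $R$, preserving each space of blocks, such that $\cL R$ is a projection onto $\rg\cL$ and
\[|Rg|+|(Rg)\circ A|\le C\eps_\gamma^{-m}|g|\]
for every block $g$ with exponent $\gamma$.
\end{lem}
\begin{proof}
This is clear if $A$ is diagonal. Let $A$ be power bounded. Then $\cN=0$ on $E_j$ whenever $|\lambda_j|=1$. Choose the remaining coordinates $z_l$ so that $|z_l\circ A|\le\theta<1$. If a block $v$ has degree $p$ in these coordinates, then $|v\circ A|\le\theta^p|v|$. So $\cL$ has a uniformly bounded inverse when $p$ is large.

For bounded $p$, the space of blocks is a direct sum of copies of one of finitely many spaces, one copy for each monomial in the other coordinates. On each copy $A^{-1}\cL=\lambda^\gamma U-\Id$, where $U$ is one of finitely many unipotent matrices. If $\lambda^\gamma\neq1$, the inverse is $O(\eps_\gamma^{-m})$. If $\lambda^\gamma=1$, fix a generalized inverse for each $U$. The bound for $(Rg)\circ A=\cL Rg+ARg$ follows. If $A^{-1}$ is power bounded, use $|v\circ A|\ge\theta^{-p}|v|$ instead.
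\end{proof}

For any formal map $A+f$ which has a linearizer, the recursion
\begin{equation}\label{eq:rec}
h=\Id+R(f\circ h)
\end{equation}
produces one. Indeed, suppose that $\cL h=f\circ h$ holds below degree $N$. The terms of $h$ of degree less than $N$ conjugate $A+f$ to $A+(f\circ h)_N+O(z^{N+1})$. By Lemma~\ref{lem:formal}(a), the homogeneous part $(f\circ h)_N$ lies in $\rg\cL$. So the equation holds in degree $N$ too.

\begin{prop}\label{prop:trees}
If all blocks of $f$ have positive height, then the solution of \eqref{eq:rec} converges.
\end{prop}
\begin{proof}
Write the homogeneous parts of $f$ as multilinear maps and iterate \eqref{eq:rec}. The part of $h$ of degree $N$ becomes a sum over planar rooted trees with $N$ leaves. Each inner vertex has at least two children, and each vertex $S$ has a colour $j(S)$, which specifies a component $E_{j(S)}$. Let $\alpha(S)\in\N_0^n$ count the colours of the leaves below $S$. There are at most $C^N$ coloured trees, and each contributes at most
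\[C^N\prod_{S\text{ inner}}\eps_{\alpha(S)-e_{j(S)}}^{-m}.\]
We bound this product for a tree with nonzero contribution.

Suppose that $S'$ lies strictly below $S$ and has the same colour. Then $\alpha(S)-\alpha(S')$ is a nonempty sum of exponents of $f$, so it has positive height. Hence $\lambda^{\alpha(S)-\alpha(S')}\neq1$.

Fix $j$ and $s$. Mark the inner vertices $S$ of colour $j$ with $0<|\lambda^{\alpha(S)}/\lambda_j-1|\le e^{-s}$, and let $N_s$ be their number. Group the leaves according to their nearest marked ancestor, those without one forming a single group. The \emph{value} of a nonempty group is the product of the eigenvalues attached to its leaves. Let $\Theta_s$ be the sum of $H_s$ over these values.

The marked vertices form a forest, so at least half of them have at most one child in it. If $S$ has none, its group has value $\lambda^{\alpha(S)}$. If $S$ has one child $S'$, the value is $\lambda^{\alpha(S)-\alpha(S')}$, which is different from $1$ and within $4e^{-s}$ of $1$. In both cases \eqref{eq:drop} applies. The groups for $s+1$ are unions of groups for $s$. Therefore $\Theta_{s+1}\le\Theta_s-N_s/2$, and
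\[\sum_sN_s\le2\Theta_1\le2N\max_lH_1(\lambda_l).\]
For each inner vertex, the logarithm of $1/\eps_{\alpha(S)-e_{j(S)}}$ exceeds the number of $s$ for which it is marked by at most $1$. Summing over $j$, we find that the product is at most $C^N$.
\end{proof}

It remains to remove the blocks of height at most $0$, which we call \emph{low}. They exist only if $J\neq\emptyset$. A low block, or its exponent $\gamma$, is \emph{$s$-small} if $0<|\lambda^\gamma-1|\le e^{-s}$. We first construct suitable weights.

\begin{lem}\label{lem:weights}
For large $s$ there are subadditive functions $w_s:\Z^n\to\R$ with the following properties on exponents $\gamma$ of blocks:
\begin{itemize}
\item[(a)] $w_{s+1}(\gamma)\le w_s(\gamma)+C$;
\item[(b)] $w_{s+1}(\gamma)\le w_s(\gamma)-1$ if $\gamma$ is $s$-small or $\hgt(\gamma)\ge1$;
\item[(c)] $w_s(\gamma)\ge0$ if $\gamma$ is low, with equality if $\gamma$ is also resonant.
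\end{itemize}
\end{lem}
\begin{proof}
Reset $H_s(1)=0$. This preserves subadditivity, and \eqref{eq:drop} still holds for $\mu\ne1$. Let $\nu_1,\dots,\nu_q$ be eigenvalues representing the distinct cosets $\lambda_j\Sigma^\times$, $j\notin J$. Define a homomorphism $\gamma\mapsto(\mu,k)$ from $\Z^n$ to $\Sigma^\times\times\Z^q$ by sending $e_j$ to $(\lambda_j,0)$ if $j\in J$, and to $(\lambda_j/\nu_a,e_a)$ if $\lambda_j\in\nu_a\Sigma^\times$. Then $\lambda^\gamma=\mu\nu^k$. For a low exponent, $k$ is $0$, or $-e_a$, or $e_b-e_a$ with $a\ne b$. Such an exponent is resonant only if $(\mu,k)=(1,0)$.

Call $(\mu,e_b-e_a)$, with $a\ne b$, an \emph{$s$-edge} from $a$ to $b$ if $|\mu\nu_b/\nu_a-1|\le e^{-s}$. In that case \eqref{eq:drop} gives $H_1(\mu\nu_b)\ge s$. Hence $H_1(\mu)\ge s/2$, provided that $s\ge s_0$ with $s_0$ large. Put $\ell_s=qH_s+(4q+2)H_1$. Define $u_{s_0}(\mu,k)=\ell_{s_0}(\mu)$ and
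\[u_{s+1}(g)=\inf\Big\{u_s(g_0)+q|k_0|+\sum_{i=1}^r(u_s(g_i)-1)\Big\}.\]
The infimum runs over all factorizations $g=g_0g_1\cdots g_r$, $r\ge0$, in which $g_0=(\mu_0,k_0)$ is arbitrary and $g_1,\dots,g_r$ are $s$-edges. These functions are subadditive. We claim that
\begin{equation}\label{eq:ulower}
u_s(\mu,k)\ge\ell_s(\mu)-qs|k|.
\end{equation}

Assume this for $s$. Then $u_s\ge1$ on $s$-edges. Given a factorization of $(\mu,k)$, split its edges into simple directed cycles and simple paths. The number of paths can be taken to be $|k-k_0|/2$, and each cycle or path has at most $q$ edges.

A cycle has product $(\mu_c,0)$ with $|\mu_c-1|\le2^qe^{-s}$. If $\mu_c\ne1$, it contributes at least $\ell_s(\mu_c)-q\ge\ell_{s+1}(\mu_c)$. If $\mu_c=1$, it contributes at least $0=\ell_{s+1}(1)$. The product of $g_0$ and all the paths has the form $(\mu_*,k)$. Together they contribute at least
\[u_s(\mu_*,k)+q|k_0|-q|k-k_0|/2\ge\ell_s(\mu_*)-q(s+1)|k|.\]
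Adding these bounds gives \eqref{eq:ulower} for $s+1$.

It follows that $u_s(1,0)=0$ for all $s$. The function $u_s^+=\max(u_s,0)$ is subadditive. From $s$ to $s+1$ it increases by at most $q|k|$, and it decreases by at least $1$ on $s$-edges. Now put
\[w_s(\gamma)=u_s^+(\mu,k)+(4q+2)H_s(\mu)-(3q+1)\,s\hgt(\gamma).\]
If $\gamma$ is an exponent with $\hgt(\gamma)\ge1$, then $|k|\le3\hgt(\gamma)$, which gives (b). If $\gamma$ is $s$-small, then either $(\mu,k)$ is an $s$-edge, or $k\in\{0,-e_a\}$ and \eqref{eq:drop} applies to $\mu$. Both cases give (b). Parts (a) and (c) are now clear.
\end{proof}

\begin{prop}\label{prop:newton}
There is a convergent change of variables $z+O(z^2)$ after which $\varphi$ has no low block.
\end{prop}
\begin{proof}
\emph{The formal scheme.} Fix a large $s_0$ and let $f_{s_0}=f$. Let $v_s$ be the image under $R$ of the sum of those low blocks of $f_s$ which are not $s$-small. Define
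\[A+f_{s+1}=(\Id+v_s)^{-1}\circ(A+f_s)\circ(\Id+v_s).\]
Then $f_{s+1}=f_s-\cL v_s+Q_s$, where
\[Q_s=[f_s\circ(\Id+v_s)-f_s]-[(v_s\circ A)\circ(\Id+A^{-1}f_{s+1})-v_s\circ A].\]
The terms of $Q_s$ of degree at most $N$ involve only terms of $f_s$ and $f_{s+1}$ of degree less than $N$.

In each degree $N$, the low blocks of $f_s$ vanish for large $s$. To see this, assume it for smaller degrees and take $s$ large. Then $Q_s=O(z^{N+1})$, and no block of degree $N$ is $s$-small. The linearizer $h$ of $A+f_s$ given by \eqref{eq:rec} has no low block below degree $N$. So the low blocks of degree $N$ of $f_s$ coincide with those of $f_s\circ h=\cL h$. They lie in $\rg\cL$ and are therefore removed at step $s$.

Let $\Pi$ be $\Id-\cL R$ on low resonant blocks and $0$ on the others. Since $\Pi\cL=0$, we have $\Pi f_{s+1}=\Pi f_s+\Pi Q_s$. Hence, degree by degree,
\begin{equation}\label{eq:future}
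\Pi f_s=-\sum_{t\ge s}\Pi Q_t.
\end{equation}

\emph{Estimates.} Let $p\ge1$ bound the norm of $\Pi$ on blocks. Put $b=m+2+\log(2p)$ and $c=b+\log(2p)$, so that $2b-m=c+2$. For $\rho>0$ define
\[\|g\|_s=\sum_{\alpha,j}|g_{\alpha,j}|\exp\Big(c\,w_s(\alpha-e_j)+c\,(1/s-\rho)(|\alpha|-1)\Big).\]
Exponents add and $w_{s+1}$ is subadditive. Using Lemma~\ref{lem:weights}(a), we obtain for $\|v\|_{s+1}\le s^{-3}$
\begin{align*}
\|g\circ(\Id+v)-g\|_{s+1}&\le\sum\|g_{\alpha,j}\|_{s+1}\big((1+\|v\|_{s+1})^{|\alpha|}-1\big)\\
&\le Cs^2\|g\|_s\|v\|_{s+1}.
\end{align*}
The constants here and below do not depend on $\rho$ or $N$. We choose first $s_0$, and then $\rho$ so large that $\|f\|_{s_0}\le e^{-bs_0}$. We claim that the truncations satisfy
\begin{equation}\label{eq:claim}
\|f_s^{\le N}\|_s\le e^{-bs}\qquad(s\ge s_0,\ N\ge1).
\end{equation}

Assume this for $N-1$ and all $s$. By Lemma~\ref{lem:R}, both $v_s^{<N}$ and $v_s^{<N}\circ A$ have norm $\|\cdot\|_s$ at most $Ce^{(m-b)s}$. Thus, for all $s\ge s_0$,
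\[\|Q_s^{\le N}\|_{s+1}\le Cs^2e^{(m-2b)s}\le e^{-(c+1)s}.\]
Now argue by induction on $s$, in degrees at most $N$. The map $f_s-\cL v_s$ consists of the blocks of $f_s$ covered by Lemma~\ref{lem:weights}(b), together with $\Pi f_s$. From $s$ to $s+1$ the weight is multiplied by at most $e^{-c}$ on the former blocks, and also on the blocks of $\Pi f_s$ with $|\alpha|-1\ge s(s+1)$. On the remaining blocks of $\Pi f_s$, Lemma~\ref{lem:weights}(c) gives $\|\cdot\|_{s+1}\le e^{c(t-s)}\|\cdot\|_{t+1}$ for $t\ge s$, and we use \eqref{eq:future}. Altogether
\[\|f_{s+1}^{\le N}\|_{s+1}\le pe^{-c}e^{-bs}+p\sum_{t\ge s}e^{c(t-s)}e^{-(c+1)t}+e^{-(c+1)s}\le e^{-b(s+1)},\]
since $pe^{-c}=e^{-b}/2$ and $s_0$ is large. This proves \eqref{eq:claim}.

By Lemma~\ref{lem:weights}(c), $v_s$ is bounded by $Cre^{-2s}$ on the polydisc of radius $r=e^{-c\rho}$. So the maps $(\Id+v_{s_0})\circ\dots\circ(\Id+v_s)$ are uniformly bounded on the polydisc of radius $r/2$. Their Taylor coefficients stabilize, and the limit is the required change of variables.
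\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:suff}]
Apply Proposition~\ref{prop:newton} and then Proposition~\ref{prop:trees}.
\end{proof}

\section{Jordan blocks}\label{sec:4}

The obstruction in this section does not involve small divisors.

\begin{thm}\label{th:jordan}
If a Koenigs matrix $A$ is not diagonalizable, then $A$ or $A^{-1}$ is power bounded.
\end{thm}
\begin{proof}
Suppose not. Then there is $j$ with $\cN\ne0$ on $E_j$ such that either $|\lambda_j|=1$, or $\lambda_j$ and some $\lambda_l$ lie strictly on opposite sides of the unit circle. Choose nonzero linear forms $x,y$ on $E_j$ with $x\circ\cN=0$ and $y\circ\cN=x$. In the second case choose also a nonzero form $w$ on $E_l$ with $w\circ\cN=0$. In the first case $w$ is omitted. Extend these forms by zero to the other $E_i$.

On polynomials which are homogeneous in $(x,y)$ and in $w$, the operator $C_A$ acts as $\tau e^{D}$, where $D=x\partial_y$ and $\tau\in\Sigma$. Whether or not $\tau=1$, the range of $\tau e^D-\Id$ contains all multiples of $x$. Fix a right inverse on these multiples.

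Let $g(x,y,w)$ be a multiple of $x$ with summable coefficients, and put $\varphi_g(z)=(1+g(z))Az$. The map $h(z)=(1+\eta(z))z$ is a linearizer if
\[\eta\circ A-\eta=(1+\eta)\,g\circ h.\]
The right side is a multiple of $x$, so this is solved degree by degree. Since $A$ is a Koenigs matrix, $h_*\cN$ converges for every $g$, by Lemma~\ref{lem:formal}(b). Its coefficients of degree $N$ are polynomials in $g$ of degree at most $N$. By Lemma~\ref{lem:baire} they are bounded by $C^N$ on the unit ball, and so are their linear parts.

The part of $h_*\cN$ which is linear in $g$ is $(D\eta_1)z$, where $\eta_1\circ A-\eta_1=g$. For a monomial $g$ we have $D\eta_1=\beta(D)g$, with
\[\beta(\zeta)=\frac{\zeta}{\tau e^\zeta-1}=\sum_{k\ge0}\beta_k\zeta^k.\]
Take $g=xy^aw^b$, where $a\to\infty$ and $b=O(a)$ is chosen so that $\log|\tau|$ stays bounded. Then $|\beta_k|\,a!/(a-k)!\le C^a$ for $k\le a$. As $a!/(a-k)!\ge(a/e)^k$, the function
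\[(\tau e^\zeta-1)\sum_{k\le a}\beta_k\zeta^k-\zeta\]
is bounded by $C^a$ for $|\zeta|\le a/e$. It vanishes to order at least $a+1$ at $0$. Evaluate it at a point $\zeta_0$ with $\tau e^{\zeta_0}=1$ and $1\le|\zeta_0|\le C$. The Schwarz lemma gives $1\le C^a(Ce/a)^{a+1}$, which is false for large $a$.
\end{proof}

\section{An extremal problem for eigenfunctionals}\label{sec:5}

In this section $A$ is a Koenigs matrix, $0\le j\le n$, and $\cC\subset\R_+^n$ is a rational polyhedral cone with at most $n+1$ facets. We assume that
\begin{equation}\label{eq:nores}
\lambda^\xi\lambda_j^m\ne1\qquad\text{for all }\xi\in\cC\cap\Z^n\setminus\{0\}\text{ and all integers }m\ge-1.
\end{equation}
If $j\ge1$, we also assume that $\xi_j=0$ on $\cC$ and that $\cN=0$ on $E_j$. A \emph{gauge} is a convex, piecewise linear, positively homogeneous function $\cC\to\R$.

\begin{thm}\label{th:cone}
There are $C,\eps>0$ and, for large $i$, gauges $G_i$ with $0\le G_{i+1}\le G_i\le C|\cdot|$ such that $G_{i+1}(k)\le G_i(k)-\eps B_i$ for all $k\in\cC\cap\Z^n$ with $0<|\lambda^k/\lambda_j-1|\le e^{-11B_i}$.
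\end{thm}

We test the Koenigs property on time-one maps of periodic vector fields. Choose logarithms $\ell_l$ of $\lambda_l$, with $\ell_0=0$, and let $L=\ell_l+\cN$ on $E_l$. For $l\ge1$ let $x_l$ be a coordinate on $E_l$ with $x_l\circ\cN=0$. If $j\ge1$, let $\mathbf v\in E_j$ satisfy $x_j(\mathbf v)=1$.

Consider triples $\gamma=(\xi,m,p)$ with $\xi\in\cC\cap\Z^n$, $|\xi|\ge2$ and $m,p\in\Z$. We require $m=0$ if $j=0$, and $m\ge-1$ otherwise. Put
\[\deg\gamma=|\xi|+m,\qquad\omega(\gamma)=\sum_l\xi_l\ell_l+m\ell_j+2\pi ip.\]
An \emph{index} is such a triple with $|\omega(\gamma)|\le\deg\gamma$. There are finitely many indices of each degree. To an index we attach the field
\[Z_\gamma(t,z)=\begin{cases}e^{2\pi ipt}\,x^\xi\,z&\text{if }j=0,\\ e^{2\pi ipt}\,x^\xi x_j^{m+1}\,\mathbf v&\text{if }j\ge1.\end{cases}\]
Let $\mathfrak g$ be the space of formal sums $f=\sum f_\gamma Z_\gamma$, and let $X_f=\partial_t+(Lz+f)\cdot\partial_z$. Then
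\[[X_0,Z_\gamma]=\omega(\gamma)Z_\gamma,\qquad
[Z_\gamma,Z_{\gamma'}]=\begin{cases}(|\xi'|-|\xi|)Z_{\gamma+\gamma'}&\text{if }j=0,\\(m'-m)Z_{\gamma+\gamma'}&\text{if }j\ge1.\end{cases}\]

The formal changes of variables $z\mapsto z+g(t,z)$, $g\in\mathfrak g$, form a group. Pull-back by them preserves $\mathfrak g$ and the family of fields $X_f$. By \eqref{eq:nores}, $\omega$ never vanishes. So the equation $[X_0,g]=f(t,z+g)$ has a unique solution in $\mathfrak g$. This means that there is a unique $h_f=\Id+g$ with $h_f^*X_f=X_0$.

For an index $\alpha$ and $f,u\in\mathfrak g$, let
\[\Psi_\alpha(f,u)=\text{the coefficient of $Z_\alpha$ in }h_f^*u.\]
This is a polynomial, linear in $u$, with $\Psi_\alpha(0,Z_\alpha)=1$. It is homogeneous of weight $\deg\alpha$ when $f_\gamma$ and $u_\gamma$ have weight $\deg\gamma$. For $v\in\mathfrak g$ it satisfies
\begin{align}
\Psi_\alpha(f,[X_f,v])&=\omega(\alpha)\Psi_\alpha(f,v),\label{eq:W1}\\
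\partial_f\Psi_\alpha(f,u)\cdot[X_f,v]&=-\Psi_\alpha(f,[u,v]).\label{eq:W2}
\end{align}
The first identity holds because $h_f^*[X_f,v]=[X_0,h_f^*v]$. For the second, pull back both $X_f$ and $u$ by $\Id+\tau v$. By uniqueness of $h_f$ this does not change $\Psi_\alpha$. Now differentiate at $\tau=0$.

The Koenigs property is used in this section only in the next lemma.

\begin{lem}\label{lem:uniform}
There is $C_1$ such that, for every index $\alpha$, we have $|\omega(\alpha)|\ge e^{-C_1\deg\alpha}$, and $|\Psi_\alpha(f,u)|\le e^{C_1\deg\alpha}$ whenever $\sum|f_\gamma|\le1$ and $\sum|u_\gamma|\le1$.
\end{lem}
\begin{proof}
Let $f$ have summable coefficients, and let $\phi_t$ be the flow of $\dot z=Lz+f(t,z)$ from time $0$. Formally $\phi_t(h_f(0,z))=h_f(t,e^{tL}z)$. Thus $h_f(0,\cdot)$ is a linearizer of the holomorphic germ $\phi_1$, whose derivative is $A$. It has no resonant block by \eqref{eq:nores}, so it converges by Lemma~\ref{lem:formal}(c). Hence $h_f(t,\cdot)$ and the inverse of its derivative are holomorphic and bounded near $0$, uniformly in $t$.

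By Cauchy's estimates, $\Psi_\alpha(f,Z_\gamma)$ and the coefficient of $Z_\alpha$ in $h_f$ are at most $C(f)^{\deg\alpha}$, for all $\alpha,\gamma$. Lemma~\ref{lem:baire} makes this uniform on the unit ball. For $f=Z_\alpha$ the latter coefficient is $1/\omega(\alpha)$.
\end{proof}

We now introduce norms on $\mathfrak g$. Let $K\ge2$. Put $q(\gamma)=1$ if $j=0$. If $j\ge1$, put $q(\gamma)=Q(|\xi|/K,m+1)$, where
\[Q(M,a)=\max_{0\le r\le1}r^ae^{-Mr}.\]
Note that $q(\gamma)\ge e^{-|\xi|}$ and that $q$ is nondecreasing in $K$. Define $c(\beta,\gamma)$ by
\[[Z_\beta/q(\beta),\,Z_\gamma/q(\gamma)]=c(\beta,\gamma)\,Z_{\beta+\gamma}/q(\beta+\gamma),\]
with $c=0$ if the bracket vanishes. Call an index \emph{simple} if $j=0$ or $m=-1$. A simple index $k$ has $q(k)=1$, and we also write $k$ for its component $\xi$.

\begin{lem}\label{lem:brackets}
We have $|c(\beta,\gamma)|\le3(\deg\beta+\deg\gamma)$. If $k$ is simple, $|k|\le K$, and $\gamma=(\xi,m,p)$ has $m\ge0$ and $|\xi|\ge2|k|$, then $|c(k,\gamma)|\ge\deg\gamma/(6K)$.
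\end{lem}
\begin{proof}
This is clear for $j=0$. The maximum defining $Q(M,a)$ is attained at $r_a=\min(1,a/M)$. So $r_{a-1}\le Q(M,a)/Q(M,a-1)\le r_a$, and also $Q(M,1)\ge r_1/e$. Hence, for integers $a\ge1$,
\[\max(a,M)\le a\,Q(M,a-1)/Q(M,a)\le3\max(a,M).\]
The first assertion follows since $Q(M+M',a+a')\le Q(M,a)Q(M',a')$. The second follows since $Q(M+1,a)\ge Q(M,a)/e$.
\end{proof}

Fix an index $\alpha$ and let $N=\deg\alpha$. For a gauge $H$ and $a,b\ge0$, put
\begin{gather*}
\|f\|=\sum_\gamma|f_\gamma|\,q(\gamma)\exp\big(H(\xi)+a|\omega(\gamma)|+b\big),\\
\Phi_K(H,a,b)=\log\max\{|\Psi_\alpha(f,u)|:\|f\|\le1,\ \|u\|\le1\}.
\end{gather*}
Only indices of degree at most $N$ matter here. The function $\Phi$ is nonincreasing in $K,H,a,b$. The key lemma says that $H$ can be lowered at a whole family of small divisors at almost no cost.

\begin{lem}\label{lem:key}
There is $\eps>0$, depending only on $n$, such that the following holds for all $B\ge B(n)$, with $K=B^2$. Let $V$ be a set of $r\le(\log B)^{4n+4}$ simple indices $k$ with $|k|\le K$ and $|\omega(k)|\le e^{-10B}$. Suppose also that $|\omega(\alpha)|\le e^{-10B}$. For a gauge $H$ define the gauge
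\[H^+(\xi)=\min\Big\{H(\xi_0)+\sum_{k\in V}\theta_k\big(H(k)-\eps B\big)\Big\},\]
the minimum being over all decompositions $\xi=\xi_0+\sum\theta_kk$ with $\xi_0\in\cC$ and $\theta_k\ge0$. Then
\[\Phi_K(H^+,e^{10B},10B)\le\Phi_K(H,e^B,B)+e^{-B}N.\]
\end{lem}

The idea is to add the terms $Z_k$, $k\in V$, to $f$ and to lower $H$ continuously. Wherever one of these terms dominates the others, \eqref{eq:W1} and \eqref{eq:W2} show that $\Phi$ hardly increases. Ties between the terms are broken at random.

\begin{proof}
Put $\Delta=(\log B)^2$, $c_0=2^{-n-1}/(n+1)$ and $\eps=c_0/(24(n+4))$.

\emph{Step 1: intermediate gauges.} For each subset of $V$ with $n+2$ elements, fix a real relation $\sum c_kk=0$, $\sum c_k=0$, $\max|c_k|=1$ supported on it. Choose $\beta_k\in[H(k)+\eps B,H(k)+2\eps B]$ so that all these relations satisfy
\begin{equation}\label{eq:generic}
\Big|\sum c_k\beta_k\Big|>(n+2)(r+1)\Delta.
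\end{equation}
This is possible, because independent uniform choices fail with probability at most $2(n+2)(r+1)\Delta r^{n+2}/(\eps B)<1$.

For $\theta\in\R_+^V$ let $\theta_{(1)}\ge\theta_{(2)}\ge\cdots$ be its entries in decreasing order. For $S\subset V$ let $\chi_S(\theta)$ be the largest minus the second largest of the $\theta_k$, $k\in S$, missing entries counting as $0$. For $0\le\tau\le\Delta/4$ put
\[\psi_{S,\tau}(\theta)=-\Delta\sum_ii\,\theta_{(i)}-\tau\chi_S(\theta).\]
Let $\pi:V\to\{1,\dots,r\}$ be an ordering. Let $p^\pi_k$ be $-\Delta\pi(k)$, decreased by $\tau$ if $k$ is the first element of $S$ and increased by $\tau$ if it is the second. Then $\psi_{S,\tau}(\theta)=\langle p^\pi,\theta\rangle$ whenever $\pi$ sorts $\theta$ in decreasing order. Moving $k$ ahead of its immediate predecessor $k'$ adds a positive multiple of $e_k-e_{k'}$ to $p^\pi$. Therefore $\psi_{S,\tau}=\max_\pi\langle p^\pi,\cdot\rangle$. In particular $\psi_{S,\tau}$ is convex, has Lipschitz constant at most $(r+1)\Delta$, and satisfies
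\begin{equation}\label{eq:psi}
\psi_{S,\tau}(\theta')-\psi_{S,\tau}(\theta)\le\langle p^{\pi},\theta'-\theta\rangle\qquad\text{if $\pi$ sorts $\theta'$.}
\end{equation}

With the same decompositions of $\xi$ as before, define the gauges
\[H_{t,S,\tau}(\xi)=\min\Big\{H(\xi_0)+\sum\theta_k(\beta_k-t)+\psi_{S,\tau}(\theta)\Big\},\]
and write $H_t=H_{t,S,0}$. Then $H_0=H$, because $\eps B\ge r\Delta$, and $H_t\le H^+$ for $t\ge3\eps B$. \emph{Every minimizing $\theta$ has at most $n+1$ nonzero entries.} Otherwise, adding a small multiple of one of our relations would lower the value, by \eqref{eq:generic}.

\emph{Step 2: reduction to a differential inequality.} We omit the subscript $K$. For $y\in\R^V$ let $\Phi(H,a,b,y)$ be the logarithm of the maximum of $|\Psi_\alpha(Y+f,u)|$ over $\|f\|,\|u\|\le1$ and $Y=\sum_{k\in V}Y_kZ_k$ with $|Y_k|\le e^{-y_k}$. It is at least $\Phi(H,a,b)$ and is nonincreasing in each argument. By the three lines theorem it is a finite convex function of the numbers $\log\|Z_\gamma\|$. In particular it is convex in $H$.

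For $0\le l\le l_*=\lfloor B/((n+4)\Delta)\rfloor$ put
\begin{gather*}
t_l=lc_0\Delta/4,\qquad a_l=e^B+l\Delta e^{5B},\qquad b_l=7B+l\Delta,\\
y^l_k=\beta_k+2B+l(n+3)\Delta,\qquad \Phi^{(l)}=\Phi(H_{t_l},a_l,b_l,y^l).
\end{gather*}
In the norm given by $(H,e^B,B)$, the competitors $Y+f$ for $\Phi^{(0)}$ have norm at most $re^{1-B}+e^{-6B}\le1$. So $\Phi^{(0)}\le\Phi(H,e^B,B)$. Also $\Phi(H^+,e^{10B},10B)\le\Phi^{(l_*)}$, since $t_{l_*}\ge3\eps B$.

Fix $l<l_*$ and $S\subset V$. Let $y_k=y^l_k$ for $k\in S$ and $y_k=y_k^{l+1}$ otherwise. The function
\[F(\tau)=\Phi(H_{t_l,S,\tau},\ a_l+\tau e^{5B},\ b_l+3\tau,\ y),\qquad0\le\tau\le\Delta/4,\]
is Lipschitz, and $F(0)\le\Phi^{(l)}$. We shall prove that
\begin{equation}\label{eq:diff}
F'(\tau)\le64e^{-3B}N\qquad\text{almost everywhere.}
\end{equation}
Granting this, we get for every $S$
\[\Phi(H_{t_l,S,\Delta/4},a_{l+1},b_{l+1},y^{l+1})\le\Phi^{(l)}+16\Delta e^{-3B}N.\]
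Average over all subsets $S$. If $\theta$ has at most $n+1$ nonzero entries, the mean of $\chi_S(\theta)$ is at least $2^{-n-1}\theta_{(1)}\ge c_0|\theta|$. Testing with a minimizer for $H_{t_{l+1}}(\xi)$, we see that the mean of $H_{t_l,S,\Delta/4}$ is at most $H_{t_{l+1}}$. Convexity and monotonicity now give $\Phi^{(l+1)}\le\Phi^{(l)}+16\Delta e^{-3B}N$. The lemma follows by summing over $l$.

\emph{Step 3: the extremal point.} Fix $\tau$ at which $F$ and all $\|Z_\gamma\|$ are differentiable, and write $\tilde H=H_{t_l,S,\tau}$. Choose a maximizer $(Y,f,u)$ with $f,u$ supported in degrees at most $N$. By the maximum principle we may take $|Y_k|=e^{-y_k}$. At this point consider the linear functionals
\[\nu=\partial_f\Psi_\alpha/\Psi_\alpha,\qquad\mu=\partial_u\Psi_\alpha/\Psi_\alpha.\]
The first order conditions say that $f$ and $u$ maximize $\operatorname{Re}\nu$ and $\operatorname{Re}\mu$ on the unit ball, and that $Y_k\nu(Z_k)\ge0$. Hence $\|\mu\|=\mu(u)=1$. As the norm is a weighted $\ell^1$ norm, it also follows that
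\[n_\gamma:=f_\gamma\nu(Z_\gamma)=\|\nu\|\,\|f_\gamma Z_\gamma\|,\qquad n'_\gamma:=u_\gamma\mu(Z_\gamma)=\|u_\gamma Z_\gamma\|.\]
So $\sum n_\gamma\le\|\nu\|$ and $\sum n'_\gamma\le1$. Euler's identity for the homogeneous polynomial $\Psi_\alpha$ gives
\begin{equation}\label{eq:euler}
\sum n_\gamma\deg\gamma\le N.
\end{equation}

As $\tau$ varies, rescale each $f_\gamma$ and $u_\gamma$ so that the norm of each term stays constant. This gives a lower bound for $F$ which is exact at our point. Therefore
\begin{equation}\label{eq:envelope}
F'(\tau)=\sum_\eta(n_\eta+n'_\eta)D_\eta,\qquad D_\eta=-\partial_\tau\log\|Z_\eta\|.
\end{equation}
In the same way, if $\theta$ is any minimizer for $\tilde H$ at the $\xi$-component of $\eta$, then
\[D_\eta=\chi_S(\theta)-e^{5B}|\omega(\eta)|-3.\]

\emph{Step 4: a dominant term.} Let $\deg\eta\le N$ and $D_\eta>0$. Then $\chi_S(\theta)>3$. Let $k$ be the element of $S$ for which $\theta_k$ is largest, and put $\gamma=\eta-k=(\xi,m,p)$. We have $\xi\in\cC$, $m\ge0$ and $|\xi|\ge(\theta_k-1)|k|\ge2|k|$. It follows that $\chi_S(\theta)\le\theta_k\le\deg\gamma$, whence
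\begin{equation}\label{eq:omega}
D_\eta\le\deg\gamma,\qquad|\omega(\gamma)|\le2e^{-5B}\deg\gamma.
\end{equation}
In particular $\gamma$ is an index.

Let $v=Z_\gamma/\|Z_\gamma\|$ and $T_{k'}=\|[Y_{k'}Z_{k'},v]\|$ for $k'\in V$. The parameter $a$ is at most $e^{10B}$, so $a|\omega(k')|\le1$. Thus, up to a factor between $1/e$ and $e$, the number $T_{k'}$ equals
\[|c(k',\gamma)|\exp\big(\tilde H(\xi+k')-\tilde H(\xi)-y_{k'}\big).\]
Use $\theta-e_k$ to estimate $\tilde H(\xi)$. In this vector $k$ has rank at most $n+1$. So \eqref{eq:psi} gives
\[\tilde H(\xi+k)-\tilde H(\xi)-y_k\ge\beta_k-t_l-(n+2)\Delta-y_k\ge-3B.\]
By Lemma~\ref{lem:brackets}, $T_k\ge e^{-4B}\deg\gamma$.

For $k'\ne k$, use $\theta'=\theta-e_k+e_{k'}$ to estimate $\tilde H(\xi+k')$, and let $\pi$ sort $\theta'$. By \eqref{eq:psi},
\[[\tilde H(\xi+k')-y_{k'}]-[\tilde H(\xi+k)-y_k]\le(y_k-\beta_k)-(y_{k'}-\beta_{k'})+p^\pi_{k'}-p^\pi_k.\]
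If $k'\in S$, then $k$ still precedes $k'$, and the right side is at most $-\Delta+2\tau\le-\Delta/2$. If $k'\notin S$, we use $\pi(k)\le n+2$, and the right side is at most $-(n+3)\Delta+(n+2)\Delta$. By Lemma~\ref{lem:brackets},
\[T_{k'}\le36e^2K^2e^{-\Delta/2}\,T_k\le T_k/(2r).\]
Together with \eqref{eq:omega}, this has the following consequence. If a functional $\vartheta$ attains its norm at $Z_\eta/\|Z_\eta\|$, then
\begin{equation}\label{eq:elliptic}
|\vartheta([X_Y,v])|\ge\|\vartheta\|\big(T_k/2-|\omega(\gamma)|\big)\ge\tfrac13e^{-4B}\|\vartheta\|\deg\gamma.
\end{equation}

\emph{Step 5: conclusion.} Both $\tilde H$ and $|\omega|$ are subadditive, and the parameter $b$ is at least $7B$. So Lemma~\ref{lem:brackets} gives
\[\|[Z_{\gamma'},v]\|\le3e^{-7B}(\deg\gamma'+\deg\gamma)\|Z_{\gamma'}\|.\]
Thus $[f,v]$ and $[u,v]$ have norm at most $6e^{-7B}N$. By \eqref{eq:euler} we also have
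\[|\nu([f,v])|\le3e^{-7B}(N+\|\nu\|\deg\gamma).\]
The identities \eqref{eq:W2} and \eqref{eq:W1} read
\begin{align*}
\nu([X_Y,v])&=-\nu([f,v])-\mu([u,v]),\\
\mu([X_Y,v])&=-\mu([f,v])+\omega(\alpha)\mu(v).
\end{align*}
If $n_\eta>0$, then \eqref{eq:elliptic} applies to $\nu$, and the first identity gives $\|\nu\|\deg\gamma\le36e^{-3B}N$. If $n'_\eta>0$, it applies to $\mu$, and the second gives $\deg\gamma\le28e^{-3B}N$. Since $D_\eta\le\deg\gamma$, inserting these bounds in \eqref{eq:envelope} proves \eqref{eq:diff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cone}]
Let $i\ge i_0$, with $i_0$ large. Each lattice point $k$ in the statement defines a simple index with $|\omega(k)|\le e^{-10B_i}$. Inside its linear span, $\cC$ is given by at most $n+1$ inequalities $a_l\ge0$, where the $a_l$ are linear forms with integer coefficients. Classify the points $k$ with $|k|\le B_i^2$ by the numbers $\lfloor i^2\log a_l(k)\rfloor\in\N_0\cup\{-\infty\}$. There are $O(i^{3n+3})$ classes. Let $V_i$ contain one point from each.

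Define $\Gamma_{i_0}=0$ and, with the $\eps$ and the decompositions of Lemma~\ref{lem:key},
\[\Gamma_{i+1}(\xi)=\max\Big\{\Gamma_i(\xi_0)+\sum_{k\in V_i}\theta_k(\Gamma_i(k)+\eps B_i)\Big\}.\]
The functions $\Gamma_i$ are nonnegative, superadditive and nondecreasing in $i$. Moreover $|\cdot|-\Gamma_{i+1}$ is the gauge $H^+$ associated with $H=|\cdot|-\Gamma_i$.

Take $\alpha=k\in V_i$. By Lemma~\ref{lem:uniform}, the value of $\Phi$ at the gauge $|\cdot|$ is at most $C_1N$. Applying Lemma~\ref{lem:key} with $B=B_{i_0},\dots,B_i$, we obtain
\[\Phi_{B_i^2}(|\cdot|-\Gamma_{i+1},e^{10B_i},10B_i)\le(C_1+1)N.\]
Test with $f=0$ and $u=Z_k/\|Z_k\|$. This shows that the left side is at least $\Gamma_{i+1}(k)-|k|-1-10B_i$. We have $N\le|k|$, and $10B_i\le C_1N$ by Lemma~\ref{lem:uniform}. Hence
\[\Gamma_i(k)+\eps B_i\le\Gamma_{i+1}(k)\le C_2|k|,\qquad C_2=2C_1+3.\]
By induction on $i$, $\Gamma_i\le C_2|\cdot|$ on all of $\cC$.

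If $k'$ is in the class of $k\in V_i$, then $k'-e^{-1/i^2}k$ and $k-e^{-1/i^2}k'$ lie in $\cC$. So
\[\Gamma_{i+1}(k')\ge e^{-1/i^2}(\Gamma_i(k)+\eps B_i)\ge\Gamma_i(k')-2C_2|k'|/i^2+\eps B_i/2.\]
Now put
\[G_i(\xi)=\Big(C_2+\sum_{l\ge i}\big(2C_2/l^2+1/B_l\big)\Big)|\xi|-\Gamma_i(\xi).\]
Then $G_i-G_{i+1}\ge\eps B_i/2$ at all the points $k'$ just considered. At points with $|k'|>B_i^2$ the difference is at least $B_i$.
\end{proof}

\section{Necessity of the length condition}\label{sec:6}

Theorem~\ref{th:cone} applies only to cones without resonances. We now assemble its conclusions for finitely many such cones.

\begin{thm}\label{th:nec}
Every Koenigs matrix satisfies the length condition.
\end{thm}

Let $A$ be a Koenigs matrix. For $J\subset F\subset\{1,\dots,n\}$ put $\cM_F=\Z^J\times\N_0^{F\setminus J}$, and let $\Sigma_F\subset\Sigma$ be its image under $\alpha\mapsto\lambda^\alpha$. Let
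\[U_s(j,F)=\{\alpha\in\cM_F:\ 0<|\lambda^\alpha/\lambda_j-1|\le e^{-s}\}.\]
Let $\mathcal R=\{k\in\Z^J:\lambda^k=1\}$. By the definition of $J$ there is $\mathbf r\in\mathcal R$ with $\mathbf r_l\ge1$ for all $l\in J$.

\begin{lem}\label{lem:patch}
The sequence $(U_s(j,F))$ is sparse in $\cM_F$ if $j=0$. It is also sparse if $\lambda_j\notin\Sigma_F$ and $\cN=0$ on $E_j$.
\end{lem}
\begin{proof}
Let $P$ be the orthogonal projection of $\R^F$ onto $\mathcal R^\perp$. It is rational and does not change the coordinates outside $J$. Let $\zeta$ be one of the linear forms $\xi\mapsto\pm(P\xi)_l$. By Lemma~\ref{lem:sparse}(a) it suffices to treat those $\alpha\in U_s(j,F)$ for which $\zeta(\alpha)=\max_l|(P\alpha)_l|$. Call this number $\rho$. It tends to infinity with $s$, uniformly in $\alpha$, since a bound on $P\alpha$ leaves only finitely many classes modulo $\mathcal R$.

The linear map $T\xi=P\xi+2\zeta(\xi)\mathbf r$ sends $\mathcal E=\R^J\times\R_+^{F\setminus J}$ into itself. As $T\alpha-\alpha$ lies in the span of $\mathcal R$, there is $k\in\alpha+\mathcal R$ with $|k-T\alpha|\le C$. For large $s$ we have
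\[\lambda^k=\lambda^\alpha,\qquad\zeta(k)=\rho,\qquad|k|\le C\rho,\qquad k_l\ge\rho-C\quad(l\in J).\]
Let $\cC=\{\xi\in\R_+^F:|\xi|\le M\zeta(\xi)\}$, with a fixed large integer $M$. Then
\begin{equation}\label{eq:inside}
k+\xi\in\cC\qquad\text{for all }\xi\in\mathcal E\text{ with }|\xi|\le\rho/2.
\end{equation}

The cone $\cC$ satisfies \eqref{eq:nores}. Indeed, $\lambda^\xi=1$ would force $\xi\in\mathcal R$ and $\zeta(\xi)=0$. If $j\ge1$, then $j\notin F$; the case $m=-1$ is excluded by $\lambda_j\notin\Sigma_F$, and $m\ge1$ by $j\notin J$. Take $G_i$ from Theorem~\ref{th:cone}, and define on $\mathcal E$
\[\tilde G_i(\xi)=\inf\{G_i(\xi_1)+M'|\xi_2|:\ \xi=\xi_1+\xi_2,\ \xi_1\in\cC,\ \xi_2\in\mathcal E\}.\]
These are length functions, nonincreasing in $i$ and $M'$-Lipschitz along $\R^J$.

If the constant $M'$ is large, then $\tilde G_i(k)=G_i(k)$ for all $i$ and all $k$ as above. To see this, let $k=\xi_1+\xi_2$ with $\xi_2\ne0$, and put $t=\rho/(2|\xi_2|)$. By \eqref{eq:inside},
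\[(1+t)G_i(k)\le tG_i(\xi_1)+G_i(k+t\xi_2)\le tG_i(\xi_1)+C\rho.\]
Since $G_i\ge0$, this gives $G_i(k)\le G_i(\xi_1)+2C|\xi_2|$.

Consequently $\tilde G_{i+1}(T\alpha)\le\tilde G_i(T\alpha)-\eps B_i+C$ when $s=11B_i$. Apply Lemma~\ref{lem:sparse}(b) to the functions $\tilde G_i\circ T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nec}]
By Lemma~\ref{lem:sparse}(a) it suffices to show that all sequences $(U_s(j,F))$ are sparse. The case $j=0$ is Lemma~\ref{lem:patch}, so let $j\ge1$.

We first claim that, if $j\notin F$, then
\begin{equation}\label{eq:cremer}
s\le C|\alpha|\qquad\text{for }\alpha\in U_s(j,F)\text{ and large }s.
\end{equation}
Let $\mathbf v$ be an eigenvector for $\lambda_j$, and let $x_l$ be as in Section~\ref{sec:5}. In the following sums $\xi$ runs over the elements of $\N_0^F$ with $|\xi|\ge2$ and $\lambda^\xi\ne\lambda_j$. The germ $Az+\sum x^\xi\mathbf v$ has the linearizer $z+\sum(\lambda^\xi-\lambda_j)^{-1}x^\xi\mathbf v$, which converges by Lemma~\ref{lem:formal}(c). Taking $\xi=\alpha+|\alpha|\mathbf r$ gives \eqref{eq:cremer}.

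Now argue by induction on the size of $F$. A sparse sequence in $\cM_{F'}$, where $F'\subset F$, is also sparse in $\cM_F$, as one sees by composing with the coordinate projection.

\emph{First case}: $\lambda_j=\lambda^\beta$ with $\beta\in\cM_F$. If $j\in F$, take $\beta=e_j$. Each $\alpha\in U_s(j,F)$ has one of three properties:
\begin{itemize}
\item it lies in $U_s(0,F)+\beta$;
\item $\alpha_l=0$ for some $l\in F\setminus J$;
\item $1\le\alpha_l<\beta_l$ for some $l\in F\setminus J$.
\end{itemize}
The first family is sparse by Lemma~\ref{lem:sparse}(c), and the second by induction. The third occurs only if $j\notin F$, and it is sparse by \eqref{eq:cremer} and Lemma~\ref{lem:sparse}(d).

\emph{Second case}: $\lambda_j\notin\Sigma_F$. If $\cN=0$ on $E_j$, use Lemma~\ref{lem:patch}. Otherwise Theorem~\ref{th:jordan} shows that $|\lambda_j|\ne1$ and that all nonzero numbers $\log|\lambda_l|$ have the same sign. In particular $|\lambda_l|=1$ for $l\in J$. For large $s$, comparing moduli shows that each $\alpha\in U_s(j,F)$ has $1\le\alpha_l\le C$ for some $l\notin J$. Again \eqref{eq:cremer} and Lemma~\ref{lem:sparse}(d) apply.
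\end{proof}

Theorem~\ref{th:main} follows from Theorems~\ref{th:suff}, \ref{th:jordan} and~\ref{th:nec}.

\section{Spectral consequences and an example}\label{sec:7}

We first record the diagonalization and the solution of the inhomogeneous Schr\"oder equation.

\begin{cor}
Let $A$ be diagonal with nonzero entries $a_1,\dots,a_d$. Suppose that $A$ satisfies the length condition and that $\varphi$ has a linearizer. Then there are holomorphic coordinates $\kappa$ with $C_\varphi\kappa^\beta=a^\beta\kappa^\beta$ for all $\beta\in\N_0^d$. The equation $f\circ\varphi-\mu f=g$ has a unique solution in $\mathcal O$ for every $g\in\mathcal O$ if and only if
\[\inf_\beta|a^\beta-\mu|^{1/(1+|\beta|)}>0.\]
If the length condition fails, some germ with derivative $A$ has a formal system of coordinates made of eigenfunctions, but no holomorphic one.
\end{cor}
\begin{proof}
Take $\kappa=h^{-1}$, where $h$ is a convergent linearizer. In these coordinates the equation is solved by dividing the Taylor coefficients of $g$ by $a^\beta-\mu$. This preserves convergence for all $g$ exactly under the stated condition. The last assertion is Theorem~\ref{th:nec}.
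\end{proof}

\begin{rem}\label{rem:brjuno}
Let $\ell(\mu)=\min\{|\alpha|:\lambda^\alpha=\mu\}$ be the word length, and let $m_s=\inf_{W_s}\ell$. The length condition can be met by multiples of $\ell$, for large $s$, exactly when $\sum1/m_s$ converges. The number of $s$ with $m_s\le m$ is $\log(1/\Omega(m))+O(1)$, where $\Omega(m)$ is the smallest nonzero divisor $|\lambda^\alpha/\lambda_j-1|$ with $|\alpha|\le m$. So this is the Brjuno--R\"ussmann condition $\sum m^{-2}\log(1/\Omega(m))<\infty$.

For $d=1$ all gauges are linear. Theorem~\ref{th:cone} then gives $\sum B_i/m_{11B_i}<\infty$, which is another proof of the necessity theorem of Yoccoz.
\end{rem}

For power bounded matrices, the eigenvalues inside the disc need only satisfy an exponential bound, whatever their Jordan blocks and resonances.

\begin{cor}\label{cor:pb}
A power bounded $A\in GL_d(\C)$ is a Koenigs matrix if and only if its restriction to the sum of the unimodular eigenspaces satisfies the length condition and, for some $C$,
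\[|\lambda^\alpha-\lambda_j|\ge e^{-C(1+|\alpha|)}\qquad\text{whenever }\lambda^\alpha\ne\lambda_j.\]
\end{cor}
\begin{proof}
The length condition passes to the restriction. It also gives $s\le H_1(\lambda^\alpha)\le C(1+|\alpha|)$ for $\lambda^\alpha\in W_s$, which is the stated bound. Conversely, work in $\N_0^n$ and let $s$ be large. If $|\lambda_j|=1$, the $\alpha$ with $|\lambda^\alpha/\lambda_j-1|\le e^{-s}$ involve only unimodular eigenvalues. If $|\lambda_j|<1$, they satisfy $1\le\alpha_l\le C$ for some $l$. Apply Lemma~\ref{lem:sparse}(a) and (d).
\end{proof}

\begin{exam}
Let $\vartheta$ be the golden mean, and let $\|\cdot\|$ denote the distance to $\Z$. Choose large Fibonacci numbers $F_\nu$ with $e^{F_\nu}\le F_{\nu+1}\le2e^{F_\nu}$, and put $p_\nu=F_1+\dots+F_\nu$. Since $\|F_\nu\vartheta\|\asymp1/F_\nu$, the numbers $p_\nu\vartheta$ converge modulo $1$ to some $\rho$, and $\|\rho-p_\nu\vartheta\|\asymp e^{-F_\nu}$.

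For any other integer $p$ of large modulus, take the least $\nu$ with $F_\nu\ge|p|$. Then $F_\nu\le2e^{|p|}$ and $\|(p-p_\nu)\vartheta\|\ge1/(CF_\nu)$. Hence $\|\rho-p\vartheta\|\ge e^{-|p|}/C$. By Corollary~\ref{cor:pb},
\[A=\begin{pmatrix}e^{2\pi i\vartheta}&0&0&0\\0&\frac12&1&0\\0&0&\frac12&0\\0&0&0&\frac12e^{2\pi i\rho}\end{pmatrix}\]
is a Koenigs matrix. Yet it has a Jordan block and infinitely many exponentially small divisors, so that Brjuno's condition fails. By Theorem~\ref{th:jordan}, adjoining any eigenvalue of modulus greater than $1$ destroys the Koenigs property.
\end{exam}

\end{document}
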